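\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
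\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Uniformization by bounded symmetric domains\\ from approximate local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact K\"ahler manifold which, near most of its points, is approximately isometric to an irreducible bounded symmetric domain of sufficiently large rank is birational to an arithmetic quotient of that domain. The permitted error depends only on the domain, and nothing is assumed at the remaining points. For klt varieties with ample canonical divisor, this gives a uniformization criterion which requires neither a holomorphic reduction of the structure group nor a Chern class equality.
\end{abstract}

\tableofcontents

\vspace{0.5cm}
{\noindent\small\textit{Keywords}: Uniformization, Hermitian symmetric spaces, klt singularities, pseudoconcavity, variations of Hodge structure, Benjamini--Schramm convergence.}

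\section{Introduction}

How can one recognize a quotient of a bounded symmetric domain among all projective varieties? For the ball, Yau \cite{yau} showed that a single equality of Chern numbers suffices. For an arbitrary domain, Simpson \cite{sim1} gave a criterion in terms of uniformizing systems of Hodge bundles. These results were extended to varieties with Kawamata log terminal (klt) singularities by Greb--Kebekus--Peternell--Taji \cite{gkpt} and by Patel \cite{pat} respectively. Graf--Patel \cite{gp1} treated klt pairs. Other criteria use holomorphic tensors; see Catanese--Di Scala \cite{cd}, Graf--Patel \cite{gp2} and Catanese--Franciosi \cite{cf}.

In higher rank, all these criteria start from an exact holomorphic structure on the tangent bundle, defined on the whole variety outside codimension two. We show that in large rank this structure need not be assumed. It is enough that the variety looks approximately like the domain on most of its volume. Let $\D$ be an irreducible bounded symmetric domain, with base point $o$ and with the invariant K\"ahler form $\omega_\D$ normalized in Section 2.

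\begin{definition}
Let $(M,\omega)$ be a K\"ahler manifold of the same dimension as $\D$. A point $x\in M$ is \emph{$\varepsilon$-regular} if there is a holomorphic embedding $\varphi$ of the geodesic ball $B(o,1)\subset\D$ into $M$ with $\varphi(o)=x$ and
\[
(1+\varepsilon)^{-1}\omega_\D\le\varphi^*\omega\le(1+\varepsilon)\omega_\D .
\]
\end{definition}

\begin{theorem}\label{main}
There is an absolute constant $r_0$ with the following property. Let $\D$ be an irreducible bounded symmetric domain of rank at least $r_0$, and let $0<\delta<1$. Then there is $\varepsilon=\varepsilon(\D,\delta)>0$ such that, if the $\varepsilon$-regular points of a compact connected K\"ahler manifold $M$ have volume at least $(1-\varepsilon)\vol(M)$, then:
\begin{enumerate}
\item $M$ is projective, and is birational to the Baily--Borel compactification $Y$ of $\D/\Gamma$ for an arithmetic lattice $\Gamma\subset\Aut(\D)$;
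\item the birational map restricts to a $(1+\delta)$-bi-Lipschitz biholomorphism, for the Riemannian metrics, between open subsets of $M$ and $Y$ of relative volume at least $1-\delta$.
\end{enumerate}
\end{theorem}

There is no bound on the volume or the diameter of $M$, and no hypothesis on its topology or canonical bundle. The geometry at the non-regular points is arbitrary. One cannot replace ``birational'' by ``isomorphic'', as small blow-ups show. In the setting of \cite{pat} we obtain the following.

\begin{theorem}\label{klt}
Let $\D$ be as in Theorem \ref{main}. There is $\varepsilon>0$ such that the following holds. Let $X$ be a projective klt variety with $K_X$ ample. Give $X_{reg}$ its K\"ahler--Einstein metric, with the same Einstein constant as $\D$. If the $\varepsilon$-regular points have relative volume at least $1-\varepsilon$, then there is a birational contraction from $X$ to the Baily--Borel compactification of an arithmetic quotient $\D/\Gamma$. If moreover $X$ is $\mathbb Q$-factorial of Picard number one, then $\Gamma$ is cocompact and $X\cong\D/\Gamma$.
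\end{theorem}

Conversely, by \cite{abb}, all but finitely many quotients of $\D$ by lattices in $\Aut^0(\D)$ have a birational model satisfying the hypothesis of Theorem \ref{main}. The theorem is false for the ball. Both facts are explained in Section 6. We have not computed $r_0$, and domains of small rank, including the exceptional ones, are not covered.

The closest earlier results known to us are of two kinds. The theorems of Min-Oo--Ruh \cite{mr} and Bamler \cite{bam} concern Riemannian metrics that are close to symmetric ones at \emph{every} point. Thom's flexible permutation stability of $SL(d,\mathbb Z)$ and $Sp(2g,\mathbb Z)$ in large rank \cite{thom} allows an arbitrary exceptional set of small density, and can be viewed as a discrete analog of Theorem \ref{main}. Neither kind of result addresses the birational class of $M$, and we use neither.

The main new point is that every set of small volume in $M$ can be avoided by a \emph{pseudoconcave} domain, on which the $\db$-equation is solvable with uniform estimates (Section 4). On this domain we correct the curvature tensor to a holomorphic tensor, and pseudoconcavity forces this tensor to be algebraic. This yields a uniformizing system of Hodge bundles on a quasi-projective variety. We then show that the associated monodromy is arithmetic and that the period map is birational (Section 5).

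Several ideas are borrowed. The integral formulas of Section 3 are of the type introduced by Matsushima \cite{mat} and used by Mok--Siu--Yeung \cite{msy}. Lemma \ref{kun} adapts Kun's expander decomposition \cite{kun}. The convexity condition in Lemma \ref{index} comes from Grauert--Riemenschneider \cite{gr}, and the use of pseudoconcavity for modular varieties goes back to Andreotti--Grauert \cite{ag}.

\section{Preliminaries}

\subsection{The curvature of \texorpdfstring{$\D$}{D}}

Let $n$ and $r$ be the dimension and rank of $\D$. Let $G_0=\Aut(\D)$, let $K_0$ be the stabilizer of $o$, and let $K$ be its complexification. The complexified Lie algebra of $G_0$ is $\fg=\fg^{-1,1}\oplus\fg^{0,0}\oplus\fg^{1,-1}$, and $T=\fg^{-1,1}$ is the tangent space at $o$. We normalize $\omega_\D$ to be $-\ddb\log(1-|z|^2)$ on minimal disks. Then $\mathrm{Ric}(\omega_\D)=-p\,\omega_\D$, where $p$ is the genus. For $r>10$ the possibilities are as follows.
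\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
Type & $T$ & $n$ & $p$ & $a$\\ \hline
$AIII$ & $\CC^r\otimes\CC^q$, $q\ge r$ & $rq$ & $r+q$ & $2$\\ \hline
$DIII$ & $\bigwedge^2\CC^m$, $r=\lfloor m/2\rfloor$ & $m(m-1)/2$ & $2m-2$ & $4$\\ \hline
$CI$ & $\Sym^2\CC^r$ & $r(r+1)/2$ & $r+1$ & $1$\\ \hline
\end{tabular}
\end{center}
In all cases $p\le 2n/r$. We write $c,C$ for positive absolute constants, and $C_\D$ for constants depending on $\D$. We choose $r_0>10$ so that the finitely many inequalities of the form $Cp<cn$ or $C\sqrt{np}<cn$ used below hold.

We work in unitary frames, and put $\Delta=\sum\nabla_i\nabla_{\bar i}$ on functions. Let $\sR_{i\bar jk\bar l}$ be the negative of the curvature tensor. It defines Hermitian operators $\sQ$ on $T\otimes T$ and $\sP$ on $T\otimes\bar T$. The operator $\sQ$ vanishes on $\bigwedge^2T$, and has eigenvalues $2$ and $-a$ on the two irreducible summands of $\Sym^2T$ \cite{cv}. Moreover $0\le\sP\le p$.

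Put $\T^{k,l}=(T^*)^{\otimes k}\otimes T^{\otimes l}$, and use the same symbol for the tensor bundle. Let $\rho_{i\bar j}=[\nabla_i,\nabla_{\bar j}]$ be its curvature, so that $\sum\rho_{i\bar i}=(k-l)p$. Let $\Pi$ be the orthogonal projection of $\T^{k,l}$ onto the invariants of the semisimple part of $K_0^0$. The action of the center of this semisimple part shows that $\Pi=0$ if $0<|k-l|\le5$.

\begin{lemma}\label{cas}
For $s\in\T^{k,l}$ we have $\sum_{i,j}|\rho_{i\bar j}s|^2\ge cn|s-\Pi s|^2$.
\end{lemma}
\begin{proof}
The operator $\sum\rho_{i\bar j}^*\rho_{i\bar j}$ is a non-negative combination of the Casimir operators of the center and of the simple factors $\mathfrak{su}(m)$ of $\mathrm{Lie}(K_0)$. Among non-trivial irreducible representations of $\mathfrak{su}(m)$, the Casimir is smallest on the standard one. So it suffices to show that each simple factor contributes at least $cn$ on its standard representation.

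In type $AIII$, the operators $\rho_{i\bar j}$ are, up to sign, $\delta_{\mu\mu'}E_{\alpha\alpha'}+\delta_{\alpha\alpha'}E_{\mu\mu'}\in\mathfrak{gl}_r\oplus\mathfrak{gl}_q$. The contributions are $q(r-1/r)$ and $r(q-1/q)$. In the other types there is one simple factor. The whole operator acts on $T$ by $\tr(\sQ^2)/n\ge(n+1)/2$, and the center contributes $p^2/n\le8$. Finally, the Casimir on $T$ is at most three times that on the standard representation.
\end{proof}

\begin{lemma}\label{eig}
If $v>0$ satisfies $\Delta v=-\lambda v$ on $\D$ with $\lambda\ge0$, then $\ddb\log v\ge-C\sqrt{np}\,\omega_\D$.
\end{lemma}
\begin{proof}
By Karpelevich's theorem (see \cite{gjt}), $v$ is an integral, against a positive measure, of solutions $e^{-\mu b}$ with $\mu\ge0$ and $b$ a Busemann function. For such a solution $\mu^2|\partial b|^2-\mu\Delta b\le0$. Laplacian comparison gives $\mu\le C\Delta b\le C\sqrt{np}$. The sectional curvature is bounded by an absolute constant, so $\ddb b\le C\omega_\D$. Hence the inequality holds for $e^{-\mu b}$. It passes to integrals, since integrals of log-plurisubharmonic functions are log-plurisubharmonic.
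\end{proof}

\subsection{Results from the literature}\label{lit}

\paragraph{(A) Pseudoconcavity.} Suppose a connected complex $n$-manifold contains a non-empty, relatively compact, smoothly bounded open set whose Levi form has a negative eigenvalue at every boundary point. Then its field of meromorphic functions has transcendence degree at most $n$ \cite{and}.

\paragraph{(B) Flat structures.} A holomorphic reduction of the tangent bundle to $K$, that is, a uniformizing system of Hodge bundles, will be called a \emph{$K$-structure}. It has three successive structure tensors, each defined when the previous ones vanish. They are holomorphic sections of bundles associated with subquotients of $\bigwedge^2T^*\otimes\fg^{i,-i}$, for $i=-1,0,1$. As $K$ is reductive, they can be viewed as sections of $\T^{2,1}$, $\T^{3,1}$ and $\T^{3,0}$. If they vanish, the structure is \emph{flat}, meaning locally isomorphic to that of the compact dual $\D^*$. Local automorphisms of the structure on $\D^*$ extend to global ones. See \cite{gui,och,hm}.

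\paragraph{(C) Representations.} Let $X$ be smooth and quasi-projective. A \emph{multivalued $1$-form} on $X$ is a finite unordered collection of holomorphic $1$-forms, defined locally off a hypersurface and locally bounded on $X$. If $\pi_1(X)$ has an unbounded Zariski dense representation in a semisimple group over a non-archimedean local field, then $X$ carries a non-zero multivalued $1$-form. This follows from work of Gromov--Schoen and Jost--Zuo, completed in \cite[Theorem A and Section 5]{bddm}. Every complex linear representation of $\pi_1(X)$ can be deformed to one underlying a polarized complex variation of Hodge structure (VHS) \cite[Theorem 10.5]{moc}.

\paragraph{(D) Arithmetic quotients.} Let $\Gamma\subset G_0$ be an arithmetic lattice, $Y$ the Baily--Borel compactification of $\D/\Gamma$, and $Y^0\subset Y$ the image of the points with trivial stabilizer. Since $r>10$, fixed loci and boundary components have codimension at least three. So $Y\setminus Y^0$ has codimension at least three, $\pi_1(Y^0)=\Gamma$, and $K_Y$ is ample. Put $L=\frac{2\pi}{p}c_1(K_Y)$.

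If $f:W\to Y$ is a morphism from a projective manifold whose image meets $Y^0$, then $f^*\omega_\D$ extends to a closed positive current in $f^*L$ with zero Lelong numbers, and its volume is $(f^*L)^{\dim W}$ \cite{mum}. Locally liftable holomorphic maps from quasi-projective manifolds to $\D/\Gamma$ are algebraic \cite{bor}. Finally, $H^2(Y^0,\RR)=H^2(\Gamma,\RR)=\RR L$ \cite[Theorem C]{bs}.

\medskip
We record two standard consequences of known results.

\begin{lemma}\label{integral}
Suppose a smooth quasi-projective variety $X$ has no non-zero multivalued $1$-form. Then $H_1(X,\mathbb Z)$ is finite. Every semisimple complex local system on $X$ underlies a VHS, and its traces are algebraic integers.
\end{lemma}
\begin{proof}
No finite \'etale cover of $X$ has a non-zero logarithmic $1$-form, so all these covers have finite $H_1$. Hence the Zariski closure of the monodromy has semisimple identity component. If some trace were not an algebraic integer, we could embed the field of matrix entries in a non-archimedean local field so that this trace has absolute value greater than one. This contradicts (C) on a finite \'etale cover. Each character variety is therefore countable, hence finite, and the last assertion of (C) applies.
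\end{proof}

\begin{lemma}\label{reg}
Let $\omega$ be a closed positive $(1,1)$-current with zero Lelong numbers on a compact K\"ahler manifold $(W,\eta)$, smooth near a compact set $Z$. For each $t>0$, the class $[\omega+t\eta]$ contains a K\"ahler form equal to $\omega+t\eta$ near $Z$.
\end{lemma}
\begin{proof}
Write $\omega=\alpha+\ddb\phi$ with $\alpha$ smooth. By \cite{dem} there are smooth $\phi_k\downarrow\phi$ with $\alpha+\ddb\phi_k\ge-t\eta/2$. The convergence is locally uniform where $\phi$ is smooth. Let $\chi$ be smooth, equal to $1$ near $Z$ and to $-1$ outside a compact subset of the smooth locus of $\omega$. Take as potential a regularized maximum of $\phi_k$ and $\phi+t'\chi$, with $t'$ small and $k$ large.
\end{proof}

\section{Revisiting Matsushima's formula}

We work with sequences indexed by $\nu$, and usually omit the index. Assertions are meant for large $\nu$, and $o(1)$ refers to $\nu\to\infty$. In Sections 3.1 and 3.2, $N=N_\nu$ is a sequence of possibly incomplete K\"ahler $n$-manifolds which is \emph{asymptotic to $\D$}. This means that the curvature tensor is uniformly $o(1)$-close to that of $\D$ in suitable unitary frames, and that each of its covariant derivatives tends uniformly to zero. We define $\Pi$ pointwise using such frames. We let $\F$ be a Hermitian holomorphic vector bundle on $N$ whose curvature is $o(1)$ in operator norm.

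\subsection{Tensor fields}

Write $\mathcal E(s)=\|\db s\|^2+\|\db^*s\|^2$.

\begin{proposition}\label{gap}
Let $s$ be compactly supported, and either
\begin{enumerate}
\item[(i)] a section of $\T^{k,l}\otimes\F$ with $k+l\le5$ and $|\Pi s|\le|s|/2$ pointwise, or
\item[(ii)] a $(0,1)$-form with values in $\T^{2,2}$.
\end{enumerate}
Then $\mathcal E(s)\ge c(\|\nabla s\|^2+n\|s\|^2)$.
\end{proposition}
\begin{proof}
In case (ii), the metric identifies $s$ with a section of $\T^{2,3}$, where $\Pi=0$. In both cases, integration by parts gives
\[
\int\sum_{i,j}\Big(\la\rho_{j\bar i}\nabla_is,\nabla_js\ra-\la\rho_{j\bar i}\nabla_{\bar j}s,\nabla_{\bar i}s\ra\Big)
=\int\sum_{i,j}\la\rho_{j\bar i}[\nabla_i,\nabla_{\bar j}]s,s\ra+o(1)\|s\|\|\nabla s\|.
\]
By Lemma \ref{cas}, the integral on the right is at least $cn\|s\|^2$.

On the left, each factor $T^*$ contributes the quadratic forms $\sQ$ in $\nabla^{1,0}s$ and $-\sP$ in $\nabla^{0,1}s$. Each factor $T$ contributes $-\sP$ in $\nabla^{1,0}s$ and $\sQ$ in $\nabla^{0,1}s$. Since $\sQ\le2+o(1)$ and $\sP\ge-o(1)$, we get
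\[
cn\|s\|^2\le\|\nabla s\|^2 .
\]
The usual Weitzenb\"ock formula gives $\mathcal E(s)\ge\frac12\|\nabla s\|^2-Cp\|s\|^2$, because its curvature terms are given by the Ricci tensor, $\sP$ and $\sQ$. The result follows from $p\le2n/r$.
\end{proof}

Take $s=\partial u$ and use $\|\partial\db u\|=\|\Delta u\|$. We find an absolute constant $c_0>0$ such that, with $\lambda=c_0n$,
\begin{equation}\label{fgap}
\|\Delta u\|^2\ge3\lambda\|\partial u\|^2\qquad\text{for all }u\in C_c^\infty(N).
\end{equation}
This $\lambda$ is fixed from now on. We may assume $\lambda\ge1$.

\subsection{Variations of Hodge structure}

\begin{lemma}\label{vhs}
There are tensor fields $\mathsf A$ on $N$, uniformly bounded and with $\nabla\mathsf A=o(1)$, with the following property. Let $\theta$ be the Higgs field of a VHS on $N$, with $\theta$ and $\nabla\theta$ uniformly bounded, and put $h_{k\bar l}=\la\theta_k,\theta_l\ra$. Then
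\[
\la\mathsf A,\nabla^{0,1}\nabla^{1,0}h\ra\ge C_\D^{-1}|\nabla\theta|^2-o(1).
\]
\end{lemma}
\begin{proof}
On $\D$ choose unit vectors $u,v$ with $\sR(u,\bar u,v,\bar v)=0$. Then $\rho_{u\bar u}v=0$. Recall that $\theta$ is holomorphic, $\nabla\theta$ is symmetric, $[\theta_u,\theta_v]=0$, and the Hodge bundles have curvature $-[\theta,\theta^*]$. Hence, for a VHS on an open subset of $\D$,
\[
(\nabla_{\bar u}\nabla_uh)(v,\bar v)=|\nabla_u\theta_v|^2+\la[[\theta_u,\theta_u^*],\theta_v],\theta_v\ra=|\nabla_u\theta_v|^2+|[\theta_u^*,\theta_v]|^2 .
\]
Let $\mathsf A$ be the $K_0$-average of $(uv)\otimes\overline{(uv)}$, where $uv\in\Sym^2T$. Since $\la\sQ(uv),uv\ra=0$, the vector $uv$ has non-zero components in both irreducible summands. So $\mathsf A$ is positive definite on $\Sym^2T$, and it is a linear combination of the identity and $\sQ$. Define $\mathsf A$ on $N$ by the same linear combination. The computation then holds up to $o(1)$.
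\end{proof}

\subsection{Divisors}

\begin{proposition}\label{div}
Let $Y$ be as in (D). Let $W$ be a projective manifold of dimension $n-1$, and $f:W\to Y$ a morphism whose image is a divisor. Then $(K_W-f^*K_Y)\cdot(f^*L)^{n-2}>0$.
\end{proposition}
\begin{proof}
Let $W^0$ be the locus where $f$ is an immersion into $Y^0$. Give it the metric $\omega=f^*\omega_\D$, and let $\mathcal N$ be its normal bundle. Choose frames with $e_n$ normal, and let $i,j$ range over $1,\dots,n-1$. The quotient map is a holomorphic unit section $\xi$ of $f^*\Omega^1_{Y^0}\otimes\mathcal N$. Put $\beta_{i\bar j}=\la\rho_{i\bar j}\xi,\xi\ra$, so that $0\le\beta\le2$ and $\tr\beta\le p$. The curvature of $\mathcal N$ is
\[
F_{i\bar j}=\la\nabla_i\xi,\nabla_j\xi\ra-\beta_{i\bar j}.
\]

By the Bianchi identity and $\sum_i\rho_{i\bar i}=p-\rho_{n\bar n}$, the tensor $\gamma_{j\bar i}=\rho_{j\bar i}+\delta_{ij}\rho_{n\bar n}$ satisfies $\sum_j\nabla_{\bar j}\gamma_{j\bar i}=0$. So the divergence of $\Xi_j=\sum_i\la\gamma_{j\bar i}\nabla_i\xi,\xi\ra$ is
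\[
\sum\la\gamma_{j\bar i}\nabla_i\xi,\nabla_j\xi\ra-\sum|\rho_{i\bar j}\xi|^2-\la\rho_{n\bar n}(p-\rho_{n\bar n})\xi,\xi\ra-\sum\la\gamma_{j\bar i}\xi,\xi\ra F_{i\bar j}.
\]
The first term is at most $C|\nabla\xi|^2$. The third is non-positive. The fourth is at most $4p$, because $-F\le\beta$. The second sum differs from the full sum in Lemma \ref{cas} by terms involving the index $n$, and these total at most $16+2p$. Thus
\[
\operatorname{div}\Xi\le C|\nabla\xi|^2-cn,\qquad|\Xi|\le C_\D|\nabla\xi|.
\]

By the Schwarz lemma, $\omega$ is dominated by a complete metric of Poincar\'e type on $W^0$. So there are compactly supported cutoffs $\chi_k\to1$ with $\int|\nabla\chi_k|^2\to0$. Integrating against $\chi_k^2$ gives $\int|\nabla\xi|^2\ge cn\vol(W^0)>p\vol(W^0)$. Therefore the curvature form $\Theta=p\omega+F$ of $K_{W^0}$ satisfies
\[
\int_{W^0}\Theta\wedge\omega^{n-2}>p\int_{W^0}\omega^{n-1}=2\pi f^*K_Y\cdot(f^*L)^{n-2}.
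\]

Blowing up $W$ does not change the number in the statement, so we may assume that $Z=f^{-1}(Y\setminus Y^0)$ is a normal crossing divisor. We have $\Theta\ge0$. The volume form of $\omega$ is locally bounded off $Z$ and has at most Poincar\'e growth along $Z$. Hence $\Theta$ extends to a closed positive current in $2\pi c_1(K_W+Z)$. By Lemma \ref{reg}, the left side above is at most $2\pi(K_W+Z)\cdot(f^*L)^{n-2}$. Finally $Z\cdot(f^*L)^{n-2}=0$, because $\dim f(Z)\le n-3$.
\end{proof}

\section{Concave domains}

In this section and the next, $(M_\nu,\omega_\nu)$ is a sequence of compact connected K\"ahler manifolds, $\varepsilon_\nu\to0$, and $|S|$ denotes the volume of a set $S$. We fix a set $G_\nu$ of $\varepsilon_\nu$-regular points, together with their charts, such that $|G_\nu|\ge(1-\varepsilon_\nu)|M_\nu|$. We pass to subsequences freely.

\subsection{Auxiliary remarks}

\begin{lemma}\label{smooth}
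After changing $\omega$ within its K\"ahler class by a relative error $o(1)$, it converges smoothly to $\omega_\D$ in the given charts of radius $1/2$. Let $N$ be the $1/4$-neighborhood of $G$. Then for each $R$, the $R$-neighborhood of $M\setminus N$ has volume $o(|M|)$.
\end{lemma}
\begin{proof}
In the chart at $x$, let $\omega_x$ be the model metric. The Poincar\'e and Dolbeault lemmas and interior elliptic estimates give $\omega=\omega_x+\ddb u_x$ on the ball of radius $0.9$, with $u_x\to0$ in $C^1$. The transition maps are holomorphic and bi-Lipschitz, so they have bounded derivatives of all orders on interior sets. Thus $\ddb(u_x-u_y)=\omega_y-\omega_x$ has bounded derivatives, and $u_x-u_y\to0$ smoothly on interior sets.

Choose a $0.1$-net in $G$. Choose cutoffs $\chi_y$ with bounded derivatives, supported in the balls of radius $0.8$ about its points, and with sum $1$ on the $0.6$-neighborhood of $G$. Then $\omega-\ddb\sum\chi_yu_y$ is uniformly close to $\omega$. In the smaller chart at $x$ it equals $\omega_x+\ddb\sum\chi_y(u_x-u_y)$. This proves the first claim.

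The ball of radius $1/4$ about any point of $\partial N$ misses $G$. So $\partial N$ is covered by $o(|M|)$ balls of radius $0.1$. A point of $N$ within distance $R$ of $M\setminus N$ is joined to $\partial N$ by a path of length at most $R$ in $\overline N$, where the geometry is bounded. This proves the second claim.
\end{proof}

In particular $N$ is asymptotic to $\D$. Call a sequence of unit vectors $u\in L^2(M)$ \emph{interior} if, for every $R$, its $L^2$-norm on the $R$-neighborhood of $M\setminus N$ tends to zero.

\begin{lemma}\label{spec}
If $u$ is interior, then no limit of its spectral measures for $-\Delta$ charges $(0,3\lambda)$.
\end{lemma}
\begin{proof}
Let $\psi$ be continuous and supported in $[a_1,a_2]\subset(0,3\lambda)$, and put $g=\psi(-\Delta)u$. By finite propagation speed for the wave equation, $\psi(-\Delta)$ is a norm limit, uniformly in $\nu$, of operators of finite propagation. So $g$ and $\Delta g$ tend to zero in $L^2$ on every fixed neighborhood of $M\setminus N$. By Caccioppoli's inequality, so does $\partial g$. Cutting off and using (\ref{fgap}) gives $\|\Delta g\|^2\ge3\lambda\|\partial g\|^2-o(1)$. But $\|\Delta g\|^2\le a_2\|\partial g\|^2$ and $\|\partial g\|^2\ge a_1\|g\|^2$. Hence $g\to0$.
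\end{proof}

We next isolate an expanding piece of $M$, following \cite{kun}. Put
\[
e(u)=\la(1-e^\Delta)u,u\ra=\tfrac12\iint|u(x)-u(y)|^2e^\Delta(x,y),
\]
and $e(S)=e(1_S)$. Let $\delta_0=1/100$. The coarea formula and Cauchy--Schwarz give Cheeger's inequality
\begin{equation}\label{cheeger}
\int_0^\infty e(\{u^2>t\})\,dt\le C\|u\|\,e(u)^{1/2}\qquad(u\ge0).
\end{equation}
Choose $R_\nu\to\infty$ and $\beta_\nu\to0$ such that the $R_\nu$-neighborhood $B$ of $M\setminus N$ satisfies $|B|\le\beta_\nu^2|M|$.

\begin{lemma}\label{kun}
There is a measurable set $P\subset M$ of positive volume such that $e(P)+|P\cap B|=o(|P|)$, and such that $e(S)>\delta_0|S|$ whenever $S\subset P$ and $0<|S|\le|P|/3$.
\end{lemma}
\begin{proof}
Suppose that $e(S)\le\delta_0|S|$ and $|S\cap B|\le\beta_\nu|S|$. Let $u$ be the spectral projection of $1_S$ to $[0,1]$. Then $\|u-1_S\|^2\le2\delta_0|S|$, and $e(u)=o(|S|)$ by Lemma \ref{spec}. By (\ref{cheeger}), some set $S'=\{u>t\}$ with $1/3\le t\le2/3$ satisfies
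\begin{equation}\label{improve}
|S\triangle S'|\le|S|/4,\qquad e(S')=o(|S|).
\end{equation}
Since this holds for every sequence of such sets, it holds uniformly in $S$.

Start with $Z=\emptyset$ and repeat the following step. Among the sets $S\subset M\setminus Z$ of positive volume with $e(S)\le\delta_0|S|$, choose one whose volume is less than twice the infimum. If $|S\cap B|>\beta_\nu|S|$, call $S$ \emph{discarded} and put $S'=S$. Otherwise take $S'$ as in (\ref{improve}), and call $S'\setminus Z$ a \emph{piece}. In both cases replace $Z$ by $Z\cup S'$. For fixed $\nu$ the heat kernel is bounded, so the volumes $|S|$ are bounded below and the process stops.

The sets $S$ are disjoint, and the discarded ones have total volume at most $\beta_\nu|M|$. Hence $\sum e(S')=o(|M|)$. At the end,
\[
\delta_0|M\setminus Z|\le e(M\setminus Z)\le\sum e(S').
\]
So the pieces have total volume $(1-o(1))|M|$. A point in a piece and a point outside it are separated by some $S'$, so $\sum_{\text{pieces}}e(P)\le2\sum e(S')$. By averaging, some piece $P$ has the first property. If $P$ came from $S$, then $|P|/3\le5|S|/12<|S|/2$. The second property follows from the choice of $S$.
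\end{proof}

Call a sequence of sets \emph{negligible} if its volume is $o(|P|)$. Put
\[
U^0=\{e^\Delta1_P>1-\delta_0/10\}\cap\{\dist(\cdot,M\setminus N)>R_\nu/2\}.
\]
Since $\|e^\Delta1_P-1_P\|_{L^1}=2e(P)$, the set $U^0\triangle P$ is negligible.

\begin{definition}
An open set $U\subset U^0$ is \emph{large} if $U^0\setminus U$ is negligible and, for every $R$, the points of $U$ within distance $R$ of $M\setminus U$ form a negligible set.
\end{definition}

The set $U^0$ is large. Indeed, $U^0\cap B$ is negligible. Moreover $e^\Delta1_P$ is uniformly Lipschitz on $N$, so the part of $\partial U^0$ where it equals $1-\delta_0/10$ is covered by $o(|P|)$ unit balls.

A large set remains large when we remove its boundary layer of a width tending slowly enough to infinity, or when we remove $o(|P|)$ closed unit balls. A diagonal argument gives the following principle.

\begin{remark}\label{shrink}
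Let $g$ be a tensor field on a large set $U$ with $\int_U|g|^2=o(|P|)$. Suppose that $g$ is uniformly Lipschitz, or that it is a section of $\T^{k,l}$ with $\sup|\db g|\to0$. Then $\sup|g|\to0$ on a smaller large set. Indeed, away from the boundary layer, interior estimates show that $\{|g|\ge t\}$ is covered by $o(|P|)$ unit balls for each $t>0$.
\end{remark}

\begin{lemma}\label{small}
Let $u\ge0$ be Lipschitz, with negligible support whose distance from $M\setminus U^0$ tends to infinity. Then $\|\partial u\|^2\ge2\lambda\|u\|^2$.
\end{lemma}
\begin{proof}
Suppose not, and normalize $\|u\|=1$. By Lemma \ref{spec}, a limit spectral measure has mass at least $1/3$ at zero. For fixed $t>0$, the function $g=e^{t\Delta}u$ therefore satisfies $\|g\|^2\ge1/3-o(1)$ and $e(g)\le1/(2t)$. Also $\|g\|_{L^1}^2=\|u\|_{L^1}^2=o(|P|)$.

Set $g$ equal to zero outside $U^0$, and wherever $g\le3\|u\|_{L^1}/|P|$. This changes $g$ by $o(1)$ in $L^2$, and the result is supported on a set of volume at most $|P|/3$. If $t$ is large, (\ref{cheeger}) gives $S\subset U^0$ with $0<|S|\le|P|/3$ and $e(S)\le\delta_0|S|/4$. By the definition of $U^0$,
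\[
|S\setminus P|\le e(S)+\la1_S,1-e^\Delta1_P\ra\le0.35\,\delta_0|S|.
\]
So $e(S\cap P)\le e(S)+|S\setminus P|\le0.6\,\delta_0|S|\le\delta_0|S\cap P|$. This contradicts Lemma \ref{kun}.
\end{proof}

\subsection{Construction of concave domains}

\begin{proposition}\label{concave}
Let $U$ be large. There are numbers $\ell=\ell_\nu\to\infty$ and continuous functions $w$ on open subsets of $U$ with the following properties. The set $\{w\le\ell\}$ is compact, and the sets $\{w<t\}$ with $0\le t\le\ell$ are large. On the collar $\{0\le w\le\ell\}$, the function $w$ is smooth and
\begin{equation}\label{w}
\Delta w=-\lambda-|\partial w|^2,\qquad\ddb w\ge-\tfrac\lambda4\omega,\qquad|\partial w|+|\partial\db w|\le C_\D .
\end{equation}
\end{proposition}
\begin{proof}
Shrinking $U$, we may assume that its distance from $M\setminus U^0$ tends to infinity. Let $\Omega=\{\dist(\cdot,M\setminus U)>1\}$. Choose $\eta=\eta_\nu\to0$, positive, such that the boundary layer of $U$ of width $3$ has volume at most $\eta^4|P|$. Put $A=1/\eta$. Choose a smooth function $\phi$ with
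\[
\phi(u)=-\lambda u\ \ (u\le1),\qquad\phi(u)=\lambda(u-2)\ \ (2\le u\le A-1),\qquad\phi(u)=0\ \ (u\ge A),
\]
and with $-\lambda u\le\phi(u)\le\lambda(u-1)_+$ for $u\ge0$. Let $\Phi$ be its primitive vanishing at zero. We minimize
\[
J(u)=\int_\Omega\big(|\partial u|^2-2\Phi(u)\big)
\]
over the functions with $A-u\in H^1_0(\Omega)$ and $\int_\Omega u^2\le\eta|P|$. Extend $u$ by $A$ outside $\Omega$. A multiple of a cutoff supported in the boundary layer is a competitor with $J\le C\eta^2|P|$. A minimizer exists, and by truncation we may assume $0\le u\le A$.

The constraint makes $\Omega\cap\{u\ge1\}$ negligible. Apply Lemma \ref{small} to $(u-1)_+\min(1,\dist(\cdot,M\setminus U))$. This gives
\[
\int_\Omega|\partial u|^2\ge2\lambda\int_\Omega(u-1)_+^2-C\eta^2|P|.
\]
Since $2\Phi(u)\le\lambda(u-1)_+^2-\lambda\min(u,1)^2$, we obtain $J(u)\ge\frac\lambda2\int_\Omega u^2-C\eta^2|P|$. (In this proof the constants multiplying $\eta^2|P|$ may depend on $\lambda$.) So $\int_\Omega u^2=O(\eta^2|P|)$, and the constraint is inactive. Thus $u$ is smooth in $\Omega$ and $-\Delta u=\phi(u)$ there. As $u\le A$, we also have $\Delta u\le\lambda u$ weakly on $M$.

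Each point of $\partial\Omega$ lies on the boundary of a unit ball on which $u=A$. The weak Harnack inequality gives $u\ge c(R)A$ within distance $R$ of $\partial\Omega$, with $c(R)>0$ independent of $\nu$. Put
\[
\ell=\tfrac13\log A,\qquad w=\log\max(u-2,1)-\ell\quad\text{on }\Omega .
\]
The collar is $\{A^{1/3}\le u-2\le A^{2/3}\}$, and its distance from $\partial\Omega$ tends to infinity. By Harnack's inequality, $2<u<A-1$ on balls about its points whose radii tend to infinity. On these balls $v=u-2$ is a positive solution of $\Delta v=-\lambda v$. This gives the first and third assertions of (\ref{w}).

Pull back by exponential maps centered at points of the collar, and normalize $v$ to be $1$ at the center. The K\"ahler structures converge smoothly to that of $\D$, and the functions subconverge to a positive eigenfunction on $\D$. Lemma \ref{eig} gives the second assertion, since $C\sqrt{np}<\lambda/4$.

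Finally, $u\ge1$ on the unit ball about each point of the collar. So the collar is covered by $o(|P|)$ unit balls, and the sublevel sets are large.
\end{proof}

We call $V=\{w<t\}$, for a regular value $t\in(0,\ell)$, a \emph{concave domain} in $U$. By (\ref{w}), the trace of $\ddb w$ on any complex hyperplane is at most $-3\lambda/4$ along $\partial V$. So the Levi form of $V$ has negative trace. This remains true for any metric that is $o(1)$-close to $\omega$. The next lemma shows in particular that concave domains are connected.

\begin{lemma}\label{index}
Let $(X,\eta)$ be a compact connected K\"ahler $n$-manifold. Let $V\subset X$ be a non-empty smoothly bounded open set whose Levi form has negative trace. Then $V$ is connected, and $\int_X\alpha^2\wedge\eta^{n-2}\le0$ for every closed real $(1,1)$-form $\alpha$ vanishing near $\overline V$.
\end{lemma}
\begin{proof}
Let $\phi_0$ be locally constant on $\overline V$. On $X\setminus V$, solve the Dirichlet problem $(\alpha-\ddb\phi)\wedge\eta^{n-1}=0$ with boundary values $\phi_0$. Then $\alpha-\ddb\phi$ is primitive, so Stokes' theorem gives
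\[
0\ge\int_{X\setminus V}(\alpha-\ddb\phi)^2\wedge\eta^{n-2}=\int_X\alpha^2\wedge\eta^{n-2}+\int_{\partial V}m\,|d\phi|^2 .
\]
Here $m$ is a positive multiple of the trace of the Levi form of $X\setminus V$, so $m>0$. This proves the inequality.

For $\alpha=0$ we get $d\phi=0$ on $\partial V$. By Hopf's lemma $\phi$ is locally constant. So $\phi_0$ extends to a locally constant function on $X$, and is constant.
\end{proof}

\subsection{Vanishing theorems}

\begin{proposition}\label{van}
Let $U$ be large, and let $V$ be a concave domain in $U$.
\begin{enumerate}
\item[(a)] Let $Z\subset U$ be a nowhere dense analytic set, and $\F$ a Hermitian holomorphic bundle on $U\setminus Z$ with curvature $o(1)$. Let $s$ be a holomorphic section of $\T^{k,l}\otimes\F$ whose norm is locally bounded on $U$. Assume either that $k+l\le5$ and $|\Pi s|\le|s|/2$, or that $k<l$ with $k,l$ independent of $\nu$. Then $s=0$ on $V\setminus Z$.
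\item[(b)] Let $\sigma_0$ be a smooth section of $\T^{2,2}$ on $U$ with $\sup|\db\sigma_0|\to0$. Then on a smaller large set there is a holomorphic section $\sigma$ with $\sup|\sigma-\sigma_0|\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a smooth non-decreasing function $\tau$ on $(-\infty,1)$ which is zero on $(-\infty,0]$ and equals $(1-x)^{-2}$ near $1$. On $\{w<\ell\}$ put
\[
t=\tau(w/\ell),\qquad\psi=\int_0^w\tau(x/\ell)\,dx,\qquad\omega'=\omega+\mu(t)\,i\partial w\wedge\db w .
\]
Here $\mu$ is smooth, $0\le\mu(t)\le\kappa t$, $\mu=0$ for $t\le t_2$, and $\mu=\kappa t$ for $t\ge2t_2$. The small constant $\kappa>0$ and the large constant $t_2$ depend only on $\D$. We have
\begin{equation}\label{tors}
|\partial w|_{\omega'}^2\le C_\D/(1+\mu),\qquad|\partial\omega'|^2_{\omega'}\le C_\D\,\mu .
\end{equation}
The metric $\omega'$ is complete, since $-\log(\ell-w)$ has bounded gradient near the boundary. Let $\|\cdot\|_\psi$ and $\mathcal E_\psi$ be defined using $\omega'$ and the weight $e^{-\psi}$. We claim that
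\begin{equation}\label{est}
\|s\|_\psi^2\le C_\D\,\mathcal E_\psi(s)
\end{equation}
for compactly supported $s$ of either kind in Proposition \ref{gap}.

First suppose $s$ is supported in $\{t\le t_1\}$, where $t_1$ is a small absolute constant, and put $\tilde s=e^{-\psi/2}s$. The inequality $|\partial w|^2\le-\Delta w$ and integration by parts give Hardy's inequality $\int|\partial w|^2g^2\le4\int|\partial g|^2$ for $g$ supported in the collar. Take $g=t|\tilde s|$. Since $|\partial t|=o(1)$ on the support,
\[
\int|\partial\psi|^2|\tilde s|^2\le Ct_1^2\|\nabla\tilde s\|^2+o(1)\|\tilde s\|^2 .
\]
On the other hand, $\mathcal E_\psi(s)\ge\frac12\mathcal E(\tilde s)-C\int|\partial\psi|^2|\tilde s|^2$. So Proposition \ref{gap} gives (\ref{est}) if $t_1$ is small.

Next suppose $s$ is supported in $\{t\ge t_1/2\}$. We use the Nakano inequality for Hermitian metrics \cite[Section 1.4]{mm}:
\[
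\tfrac32\mathcal E_\psi(s)\ge\int\Big(\la[i\Theta,\Lambda]s,s\ra-C_\D|\partial\omega'|^2|s|^2\Big)e^{-\psi},
\]
where $\Theta$ is the curvature of the weighted bundle. In degrees $(0,0)$ and $(0,1)$, the weight contributes minus the $\omega'$-trace of
\[
\ddb\psi=t\,\ddb w+\ell^{-1}\tau'(w/\ell)\,i\partial w\wedge\db w
\]
on the whole tangent space or on a hyperplane, respectively. Such a trace of $\ddb w$ has the form $\tr(\Upsilon\,\ddb w)$, where $0\le\Upsilon\le1$ and $1-\Upsilon$ has rank at most two. By (\ref{w}) it is at most $-\lambda/2$. By (\ref{tors}) and $\tau'\le C(1+\tau)^{3/2}$, the second summand contributes $o(1)(1+t)$.

The remaining curvature and torsion terms are bounded by $Cp$ where $t\le t_2$, and by $C_\D(1+\kappa t)$ elsewhere. Since $r$ is large, $t_1\lambda/4>Cp+1$. Choosing $\kappa$ small and $t_2$ large proves (\ref{est}) in this case.

The general case follows by a partition of unity depending on $t$, whose gradient is $o(1)$. For sections of $\T^{k,l}\otimes\F$ with $k<l$, the second argument alone proves (\ref{est}). Indeed, where $t\le t_2$ the bundle contributes $(l-k)p-o(1)>0$.

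For (a), note that $s$ is bounded on $\{w\le\ell\}$, and that $\|s\|_\psi<\infty$ because $(1+\mu)e^{-\psi}$ is uniformly bounded. By completeness, and because $Z$ has zero capacity, there are compactly supported cutoffs $\chi_k\to1$ on $\{w<\ell\}\setminus Z$ with $\mathcal E_\psi(\chi_ks)\to0$. So $s=0$.

For (b), completeness and (\ref{est}) allow us to solve $\db g=\db\sigma_0$ with $\|g\|_\psi^2\le C_\D\|\db\sigma_0\|_\psi^2=o(|P|)$. Put $\sigma=\sigma_0-g$, and apply Remark \ref{shrink} on $\{w<0\}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Suppose the theorem fails for some $\delta$, and take counterexamples $M_\nu$ with $\varepsilon_\nu\to0$. We show in five steps that the conclusion holds along a subsequence. Since Proposition \ref{van} applies to arbitrary sequences of sections, the vanishing statements below hold, for large $\nu$, for all the sections in question simultaneously.

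\medskip\noindent\textbf{Step I. An algebraic flat $K$-structure.}
By Proposition \ref{van}(a), $H^0(M,\Omega_M^2)=0$. So $M$ is projective by Kodaira's theorem.

Let $\sQ_\D\in\T^{2,2}$ be the curvature operator of $\D$, and let $O$ be its $GL(T)$-orbit. The moment map at $\sQ_\D$ is $K_0$-invariant, hence scalar. It is traceless because scalars act trivially on $\T^{2,2}$. By the Kempf--Ness theorem, $O$ is closed, and the stabilizer of $\sQ_\D$ is the complexification of its unitary stabilizer $K_0$. So $O\cong GL(T)/K$. By the holomorphic slice theorem \cite{snow}, an invariant neighborhood of $O$ has an equivariant holomorphic retraction onto $O$.

The curvature operator $\sQ$ of $M$ satisfies $\db\sQ=o(1)$ on $U^0$. Apply Proposition \ref{van}(b), followed by the retraction. We obtain a holomorphic tensor $\sigma$ on a large set, with values in $O$ and with $\sup|\sigma-\sQ|\to0$. This is a $K$-structure. By (B) and Proposition \ref{van}(a), it is flat on a concave domain $V_1$.

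The domain $V_1$ is connected and contains a relatively compact concave domain. By (A), the coefficients of $\sigma$ in a rational frame are algebraic over $\CC(M)$. Let $M'\to M$ be the normalization of $M$ in the field they generate. This finite map has a meromorphic section over $V_1$. By finiteness and normality, the section is an open holomorphic embedding. Now $\sigma$ is a rational tensor on $M'$. Let $X\subset M'_{reg}$ be the Zariski open set where it is regular. Then $V_1\subset X$, and by the identity theorem $\sigma$ defines a flat $K$-structure on all of $X$.

\medskip\noindent\textbf{Step II. The monodromy is Zariski dense.}
A multivalued $1$-form on $X$ is a locally bounded section of $\T^{1,0}\otimes\F$, where $\F$ is a flat permutation bundle defined off a hypersurface. It vanishes by Proposition \ref{van}(a). Thus Lemma \ref{integral} applies to $X$.

Let $\fa$ be the local system of holomorphic vector fields preserving $\sigma$. By (B), its fibers are isomorphic to $\fg$. Evaluation is a non-zero section of $\T^{0,1}\otimes\fa^*$. So $\fa$ is not unitary, by Proposition \ref{van}(a).

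Suppose that $0\ne\fb\subsetneq\fa$ is a local subsystem. Filter $\fa\otimes\mathcal O_X$ by order of vanishing. The associated graded bundle is the system of Hodge bundles with fiber $\fg$. At a general point, $\operatorname{gr}\fb$ is a graded subspace of $\fg$ that is stable under $A_i=\operatorname{ad}e_i$, for a unitary basis $e_i$ of $\fg^{-1,1}$. If $\pi$ is the orthogonal projection onto it, then
\[
\tr\Big(\pi\sum[A_i,A_i^*]\Big)=\sum\|(1-\pi)A_i^*\pi\|^2>0,
\]
because $\fg$ is simple. The left side is a positive multiple of $\dim\fb^{-1,1}-\dim\fb^{1,-1}$; this is Simpson's inequality \cite[Corollary 9.3]{sim1}. Taking determinants of the graded pieces gives a non-zero section of $\T^{k,l}\otimes(\det\fb)^{-1}$ with $k<l\le\dim\fg$. Since $H_1(X,\mathbb Z)$ is finite, $\det\fb$ is unitary. This contradicts Proposition \ref{van}(a).

So $\fa$ is irreducible and has infinite monodromy group $\Gamma\subset\Aut(\fg)$. The Lie algebra of the Zariski closure of $\Gamma$ is a non-zero invariant subspace of $\fg$, and therefore equals $\fg$.

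\medskip\noindent\textbf{Step III. The monodromy is arithmetic.}
Let $\iota=\iota_\nu$ be any field automorphism of $\CC$. By Lemma \ref{integral}, the conjugate $\fa^\iota$ underlies a VHS. By Zariski density we may take its Hodge decomposition to be a grading of Lie algebras, polarized by a flat real form \cite[Section 4]{sim2}. Let $\theta$ be its Higgs field.

Only finitely many period domains can occur. By the Schwarz lemma and Cauchy estimates, $\theta$ and its derivatives are uniformly bounded on a large set. Integrate Lemma \ref{vhs} against a cutoff equal to $1$ outside the boundary layer, and integrate by parts once. This gives $\int|\nabla\theta|^2=o(|P|)$. By Remark \ref{shrink}, $\nabla\theta\to0$ uniformly on a smaller large set.

Thus every limit of these variations, taken about points of this set, is a VHS on a ball in $\D$ with $\nabla\theta=0$. The curvature then annihilates $\theta$, which means that
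\[
\theta(\sR(u,\bar v)z)=[[\theta_u,\theta_v^*],\theta_z].
\]
So $\theta$ extends to a homomorphism from $\fg$ to the fiber of $\fa^\iota$, compatible with gradings and adjoints. This homomorphism is zero or an isomorphism. Restrict to a concave domain $V$ whose closure lies well inside the large set. Since $V$ is connected, one alternative holds in the limit at all of its points.

In the first case, $\theta\to0$ uniformly on $V$. The Hodge bundles then have curvature $o(1)$, so $\theta=0$ by Proposition \ref{van}(a). Hence $\fa^\iota$ is unitary.

In the second case, the period domain is $\D$. Near $\overline V$, the local period maps $f$ are local biholomorphisms satisfying
\begin{equation}\label{close}
f^*\omega_\D-\omega=o(1),\qquad f^*\sQ_\D-\sQ=o(1).
\end{equation}
Consider the holomorphic tensor $s=f^*\sQ_\D-\sigma$. At each point it is a short chord of $O$ near $\sQ_\D$. So it is almost tangent to $O$ at $\sQ_\D$. That tangent space is $\mathfrak{gl}(T)/\fg^{0,0}$, which by Schur's lemma has no invariants under the semisimple part of $K_0^0$. Hence $|\Pi s|\le|s|/2$, and $s=0$ by Proposition \ref{van}(a). It follows, by analytic continuation, that $f$ is a developing map for the flat structure on $X$. In particular $\fa^\iota\cong\fa$.

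We have shown that for large $\nu$, every conjugate of $\fa$ is unitary or isomorphic to $\fa$. For $\iota=\mathrm{id}$ the second case holds, so $\Gamma\subset G_0$. The traces of $\Gamma$ are algebraic integers, and every non-identical embedding of the trace field makes $\Gamma$ relatively compact. By the standard arithmeticity criterion (see \cite[Section 12.2]{dm}), $\Gamma$ lies in an arithmetic lattice $\Lambda\subset G_0$. The period map $X\to\D/\Lambda$ is dominant, and algebraic by (D). So $\Gamma$ has finite index in $\Lambda$.

Let $Y$ be the Baily--Borel compactification of $\D/\Gamma$. Choose a smooth projective compactification $\widehat X$ of $X$ with morphisms
\[
M\xleftarrow{\ \pi\ }\widehat X\xrightarrow{\ f\ }Y .
\]
Fix a concave domain $V\Subset V_1$ such that (\ref{close}) holds near $\overline V$.

\medskip\noindent\textbf{Step IV. The map $f$ is birational.}
Call a prime divisor on $\widehat X$ \emph{exceptional} if its image under $f$ is not a divisor. Exceptional divisors and ramification divisors of $f$ miss $\overline V$. We claim that every prime divisor missing $\overline V$ is exceptional.

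Suppose not. Let $W=\sum W_i\ne0$ be a reduced sum of non-exceptional prime divisors missing $\overline V$, which includes all non-exceptional ramification divisors. After blowing up away from $\overline V$, we may assume that $W$ is smooth. Put $q(D,D')=D\cdot D'\cdot(f^*L)^{n-2}$.

By Grauert--Riemenschneider vanishing, $f_*\mathcal O(K_{\widehat X}+W)\to f_*\mathcal O(K_W)$ is surjective. So for a sufficiently ample divisor $H$ on $Y$, the linear system $|K_{\widehat X}+W+f^*H|$ has no base points on $W$ over the locus where $f|_W$ is finite. The complement of this locus has dimension at most $n-3$. Let $E_0$ be the exceptional part of the fixed divisor of this system. Then $q(E_0,W_i)=0$. Write
\[
Z=\sum m_iW_i+(\text{exceptional divisors})\equiv K_{\widehat X}+W-E_0-f^*K_Y,
\]
where $m_i\ge1$ is the ramification index along $W_i$. Adjunction and Proposition \ref{div} give $q(Z,W_i)>0$. For an exceptional prime divisor $E$,
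\[
q(Z,E)=q(K_{\widehat X}+W+f^*H-E_0,\,E)\ge0,
\]
since $E$ is not a fixed component of the system on the right. So the positive part $Z_+$ of $Z$ satisfies
\[
q(Z_+,Z_+)\ge q(Z,Z_+)>0 .
\]

On the other hand, the class of $Z_+$ is represented by a form vanishing near $\overline V$. By Lemma \ref{reg}, there are K\"ahler forms whose classes tend to $f^*L$ and which converge to $f^*\omega_\D$ near $\overline V$. By (\ref{close}), the Levi form of $V$ has negative trace for these forms. Lemma \ref{index} gives $q(Z_+,Z_+)\le0$. This contradiction proves the claim.

The normalization of $Y$ in $\CC(X)$ is therefore \'etale over $Y^0$, by purity of the branch locus. The fundamental group of a Zariski open subset of $X$ surjects onto $\Gamma=\pi_1(Y^0)$. So this cover is trivial, and $f$ is birational. By Zariski's main theorem, $f$ is an open embedding near $\overline V$.

\medskip\noindent\textbf{Step V. The map $\pi$ is birational.}
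Since $V$ is large, it supports a function $0\le\chi\le1$ with $\int\chi^2=(1-o(1))|V|$ and $\|\nabla\chi\|^2=o(|V|)$. By Kazhdan's property (T), the spectral gap of $\D/\Gamma$ is bounded below independently of $\Gamma$. So
\[
\int\chi^2-\Big(\int\chi\Big)^2\big/\vol(Y)=o(|V|),
\]
which gives $\vol(Y)=(1+o(1))|V|$.

By (D), we can write $\pi^*[\omega]=b\,f^*L-E$, with $b>0$ and $E$ an exceptional $\RR$-divisor. The negativity lemma shows that $E$ is effective. Both $\pi^*[\omega]$ and $f^*L$ are nef, so
\begin{equation}\label{volume}
\deg(\pi)\,|M|\le b^n\vol(Y).
\end{equation}

Near $\overline V$, the $\partial\db$-lemma gives $b\,f^*\omega_\D-\omega=\ddb\phi$ with $\phi$ smooth. The function $\phi$ cannot be strictly plurisubharmonic near $\overline V$. Otherwise its maximum on $\overline V$ would lie on $\partial V$. At that point $\ddb\phi$ would be bounded above, on the complex tangent space, by a non-negative multiple of the Levi form, which has negative trace. By (\ref{close}) we conclude that $b\le1+o(1)$.

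Now (\ref{volume}) gives $\deg(\pi)|M|\le(1+o(1))|V|$. Hence $\deg\pi=1$ and $|V|=(1-o(1))|M|$. So $f\circ\pi^{-1}$ is birational, and its restriction to $V$ has the properties required in the theorem. \qed

\section{Uniformization of klt varieties}

\subsection{Sufficient conditions}

\begin{proof}[Proof of Theorem \ref{klt}]
The K\"ahler--Einstein metric on $X$ exists and has bounded potentials \cite{egz}. Let $M\to X$ be a projective resolution which is an isomorphism over $X_{reg}$. After shrinking the charts slightly and discarding a set of small volume, we may assume that all charts lie in one compact subset of $X_{reg}$. By Lemma \ref{reg}, $M$ has a K\"ahler metric satisfying the hypothesis of Theorem \ref{main} with $2\varepsilon$, using these charts. So $X$ is birational to some $Y$.

The domain $V$ of Section 5 has closure in $X_{reg}$, and the birational map is an isomorphism near $\overline V$. By Step IV, every prime divisor of $Y$ meets $\overline V$. So the inverse map contracts no divisor, and $X\dashrightarrow Y$ is a birational contraction.

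A divisor $E$ contracted by this map satisfies $h^0(X,mE)=1$ for all $m\ge0$. If $X$ is $\mathbb Q$-factorial of Picard number one, there is no such divisor. Then $X$ and $Y$ are isomorphic in codimension one. Both have ample canonical divisor, so $X\cong Y$. The Baily--Borel compactification is not klt at its boundary points \cite{mum}, so $\Gamma$ is cocompact.
\end{proof}

In the last case, $X$ is a quotient of the kind characterized in \cite[Theorem 1.1]{pat}. The uniformizing system of Hodge bundles and the $\mathbb Q$-Chern class equality, which are hypotheses there, are thus consequences of the approximate metric condition.

\subsection{Necessary conditions}

\begin{proposition}
Let $\D$ be as in Theorem \ref{main}, and let $\varepsilon>0$. For all but finitely many conjugacy classes of lattices $\Gamma\subset\Aut^0(\D)$, the $\varepsilon$-regular points of $\D/\Gamma$ have relative volume at least $1-\varepsilon$. The same holds for a suitable K\"ahler metric on a resolution of its Baily--Borel compactification.
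\end{proposition}
\begin{proof}
By \cite[Theorem 1.5]{abb}, quotients by pairwise non-conjugate lattices converge to $\D$ in the Benjamini--Schramm sense. That is, for each $R$, the relative volume of the set of points with injectivity radius less than $R$ tends to zero. This is the first assertion. The second follows from (D) and Lemma \ref{reg}.
\end{proof}

\begin{remark}
Theorem \ref{main} fails for the ball of dimension at least two. Take a compact ball quotient $Y$ with injectivity radius greater than $2$ and non-constant Albanese map $Y\to A$. Pull back by multiplication by $m$ on $A$, to get \'etale covers $Y_m\to Y$ with maps $Y_m\to A$. Let $M_m\to Y_m$ be a double cover branched along the preimage of a general member of $|2H|$, where $H$ is very ample on $A$.

The volume of the branch divisor is $O(m^{-2})\vol(Y_m)$. By Lelong's inequality, so is the volume of its unit neighborhood. Hence for large $m$, a small K\"ahler perturbation of the pulled back metric satisfies the hypothesis of the theorem. Varying the branch divisor gives uncountably many birational classes, because $M_m$ is canonically polarized and has only finitely many surjective morphisms to $Y_m$. But there are only countably many ball quotients of finite volume.
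\end{remark}

\end{document}
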